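\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}

\begin{document}

\noindent
{\bf\large Layered models of last passage percolation and the space-time joint distributions of the directed landscape}

\begin{quote}\small
The distribution of a single last passage time can be written as an average over the unitary group. We extend this to any finite number of passage times, with sources and targets placed freely in space and time. The scaling limit is a convergent series of contour integrals for the joint distribution of passage times of the directed landscape through prescribed bounded intervals at intermediate times. All finite-dimensional distributions of the landscape follow by an inversion formula, on sending the two outermost endpoints to infinity.
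\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The exact theory of last passage percolation began with paths joining one pair of points. For example, let $L$ be the length of the longest increasing chain in a Poisson process of intensity $\lambda$ in the unit square. Then \cite{Ge90,Ra98}
\begin{equation}\label{ges}
\Pr(L\le l)=e^{-\lambda}\Big\langle\prod_{j=1}^l e^{2\sqrt\lambda\cos\theta_j}\Big\rangle_{U(l)},
\end{equation}
and this leads to the Tracy--Widom limit \cite{BDJ99}. Baik and Rains \cite{BR01} found the analogues of (\ref{ges}) for lattice models and symmetric environments. Forrester and Rains \cite{FR07} derived them from non-intersecting paths. The Bernoulli model of \cite[\S3]{FR07} is our starting point.

The joint limit of all passage times is the directed landscape $\cL(x,t;y,t')$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. Its constructions and characterizations \cite{DOV,DS26,DZ24} are probabilistic, and distribution functions have been found for particular marginals. These include one source with targets at one time \cite{PS02} or several times \cite{JR21,Li22}, one initial profile observed at one time \cite{MQR} or several times \cite{LL25}, and one point of a geodesic \cite{Li22b}. Shift invariance \cite{BGW,Da22} reduces some crossing configurations to these. We know of no published formula for several sources and several targets at unrelated times.

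That is the problem treated here. We cut space at each relevant time into bounded intervals, called gates, and record the best passage time through every sequence of gates. The resulting random vector lies in a polyhedral cone. Theorem \ref{main} evaluates its distribution function throughout this cone, and Theorem \ref{inv} recovers its law. The maximization over the continuum of intermediate positions is done exactly. Unrestricted passage times are obtained by sending the outermost endpoints $\pm X$ to infinity, with error $O(e^{-cX^3})$. The form of the series does not depend on $X$, but we have not taken this last limit inside the series.

The main step is Proposition \ref{gate}, by which joining two layers of the environment along a gate amounts to applying one Demazure operator. It was suggested by the analogy between bounds on passage times and rank conditions on matrices \cite{KM05}. We also borrow the string property of Demazure crystals \cite{Ka93}, the operator calculus of \cite{LS90}, the encoding of passage times by Monge arrays \cite{Ti15}, and Day's formula for Toeplitz determinants \cite{Day}.

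The formula is stated in Section 2. Sections 3 to 5 treat the Bernoulli model, first with one layer and then with several. Limits are taken in Sections 6 and 7, and the inversion is given in Section 8.

\section{The directed landscape with gates}

Fix times $t_0<\dots<t_T$ and points $x_0<\dots<x_s$, and put $D=x_s-x_0$. Layer $r$ is the time interval $[t_{r-1},t_r]$. The gates at each time are the intervals $I_g=[x_{g-1},x_g]$. A {\it route} $\gamma$ consists of one of the points at a time $t_p$, one at a later time $t_q$, and a gate at each time in between. Set
\begin{equation}\label{route}
\cL(\gamma)=\max\sum_{r=p+1}^q\cL(z_{r-1},t_{r-1};z_r,t_r),
\end{equation}
where $z_p,z_q$ are the two points and the other $z_r$ range over the gates of $\gamma$.

We first describe the levels with which the $\cL(\gamma)$ are compared. For an array $(A_{ij})_{i,j\ge0}$ put
\begin{equation}\label{def}
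d_{ij}=A_{i-1,j}+A_{i,j-1}-A_{ij}-A_{i-1,j-1},
\end{equation}
entries with an index $-1$ being zero. The array is {\it Monge} if $d_{ij}\ge0$ for $i,j\ge1$. Its entry in the last row and last column is written $A_*$.

Give each gate at time $t_r$ the {\it labels} $1,\dots,n$, where $n=n_r$, $n_0=n_T=0$, and $n_r\ge1$ otherwise. Each gate has its own real numbers $\delta_1,\dots,\delta_n$, and the {\it toll} of label $j$ is $\delta_j+\dots+\delta_n$. Layer $r$ has an array $A^r$ indexed by the lists
\begin{align*}
\text{rows (time $t_{r-1}$):}&\quad x_s,\ \text{labels of }I_s,\ x_{s-1},\ \dots,\ \text{labels of }I_1,\ x_0,\\
\text{columns (time $t_r$):}&\quad x_0,\ \text{labels of }I_1,\ x_1,\ \dots,\ \text{labels of }I_s,\ x_s .
\end{align*}
The labels of a gate are in increasing order in both lists. Crossing a gate takes $n+1$ steps, numbered $0,\dots,n$. The data $(A,\delta)$ are {\it admissible} if each $A^r$ is Monge, and its increment $\Delta$ over step $j$ of a gate, in any row or column, satisfies
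\begin{equation}\label{adm}
\Delta\ge0\quad(j<n),\qquad \Delta\le\delta_j\quad(j>0).
\end{equation}
A choice of one label in each gate of $\gamma$ selects an entry of $A^r$ for each layer which $\gamma$ traverses. Define
\begin{equation}\label{lev}
a(\gamma)=\min_{\rm labels}\big(\text{sum of the selected entries and of the tolls}\big).
\end{equation}
We show in Section 8 that every point of the cone mentioned in the Introduction has this form.

Call the data {\it generic} if the $\delta$'s and the $d^r_{ij}$, $(i,j)\ne(0,0)$, are linearly independent over $\mathbb Q$. The inequalities are then strict. Generic data are dense among admissible data, since the latter form a convex set with the interior point $A_{ij}=i+j-\eta ij$, $\delta_j=2$ ($\eta>0$ small).

Next we define the coefficients of the series. For $k$-tuples $X,Y,Z$ let $\Sigma Z=\sum z_i$ and
$$
R(X,Y)=\prod_{i,j}(y_j-x_i),\qquad [dZ]=\frac1{k!}\prod_{i\ne j}(z_i-z_j)\prod_i\frac{dz_i}{2\pi\ii}.
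$$
To {\it average $Z$ between $X$ and $Y$} is to form
\begin{equation}\label{br}
\langle f\rangle_{X,Y}=R(X,Y)\int\frac{f(Z)\,[dZ]}{R(X,Z)R(Z,Y)}
\end{equation}
along upward vertical lines with $X$ on the left and $Y$ on the right, and to continue analytically. We integrate one variable at a time, each on its own line. Every integrand will be a finite sum of rational functions times exponentials $e^{\sigma z}$ with $\sigma$ real and non-zero. Such a term is evaluated by residues, closing to the left if $\sigma>0$ and to the right if $\sigma<0$.

Fix $\mathbf k=(k_1,\dots,k_T)$ and put $k_0=k_{T+1}=0$. Attach a $k_r$-tuple $Z^r_{ij}$ to each entry of $A^r$. For a gate $I$ at time $t_r$ put $K=k_r+k_{r+1}$. Let $U_j$ $(0\le j\le n)$ be the $K$-tuple $(Z^r_{0q},Z^{r+1}_{p0})$, where $q$ and $p$ are the column and row reached by step $j$ of the gate. Put $M_0=U_0$ and introduce further $K$-tuples $M_1,\dots,M_n$. Independently for each gate, let $\kappa\in\mathbb R^K$ have the GUE density proportional to $\Delta(\kappa)^2e^{-\|\kappa\|^2/4|I|}$, where $\Delta(\cdot)$ is the Vandermonde product. Set
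$$
B_\kappa(Z)=\frac{\det[e^{\kappa_iz_j}]}{\Delta(\kappa)\Delta(Z)}\prod_{j<K}j!.
$$
Starting from
\begin{equation}\label{int}
\prod_{r=1}^T\prod_{(i,j)\ne(0,0)}e^{d^r_{ij}\Sigma Z^r_{ij}}\ \prod_{\rm gates}\Big(B_\kappa(M_n)\prod_{j=1}^ne^{\delta_j(\Sigma U_j-\Sigma M_j)}\Big),
\end{equation}
perform the following operations.
\begin{enumerate}
\item[(i)] In each gate average $M_j$ between $M_{j-1}$ and $U_j$, for $j=n,\dots,1$.
\item[(ii)] In each layer average $Z^r_{ij}$, $(i,j)\ne(0,0)$, between $Z^r_{i-1,j}$ and $Z^r_{i,j+1}$. Take the rows in decreasing order, and each row in increasing order of $j$. Here $Z^r_{00}=Z^r_{-1,j}=v^r$, and the tuple beyond the last column is $u^r$.
\item[(iii)] Take the expectation over the $\kappa$'s.
\end{enumerate}
Call the result $H_{\mathbf k}(v,u)$. For generic data we will see that it is well defined and entire, and that it extends continuously to all admissible data.

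Let $\Gamma$ be the boundary of $\{|z|\ge1,\ |\arg z|\le\pi/3\}$, and orient both $\Gamma$ and $-\Gamma$ upwards. Put
$$
\theta^r_-(z)=\tfrac13(t_r-t_{r-1})z^3-Dz^2-A^r_{00}z,\qquad
\theta^r_+(z)=\tfrac13(t_r-t_{r-1})z^3+Dz^2-A^r_*z .
$$

\begin{thm}\label{main}
For all admissible data,
\begin{multline}\label{F}
\Pr\big(\cL(\gamma)\le a(\gamma)\text{ for every route }\gamma\big)\\
=\sum_{k_1,\dots,k_T\ge0}\int H_{\mathbf k}(v,u)\prod_{r=1}^T\Bigg(\frac{(-1)^{k_r}}{k_r!^2}\det\Big[\frac1{v^r_i-u^r_j}\Big]^2\prod_{i=1}^{k_r}e^{\theta^r_-(v^r_i)-\theta^r_+(u^r_i)}\frac{dv^r_i\,du^r_i}{(2\pi\ii)^2}\Bigg),
\end{multline}
where $v^r_i\in\Gamma$ and $u^r_i\in-\Gamma$. The sum and the integrals converge absolutely.
\end{thm}

For $T=1$, $s=0$ we have $H=1$, and (\ref{F}) is the Fredholm series of the Tracy--Widom law. In general $H$ does not depend on the times.

\section{Bernoulli variables and Demazure operators}

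Take letters $1,\dots,k$ with weights $b=(b_1,\dots,b_k)$. A {\it column} is a set of letters written in decreasing order. A column with parameter $w$ has weight $\prod(wb_x)$, the product being over its letters. Write
$$
\psi_w(Z)=\prod_i(1+wz_i),\qquad \det Z=\prod_iz_i,\qquad \phi_w(Z)=\psi_w(Z)/\det Z,
$$
and $\psi_W=\prod_{w\in W}\psi_w$. After division by $\psi_w(b)$ the letters of a column are independent Bernoulli variables. The longest weakly increasing subword of a string of columns gives the last passage time of \cite[\S3]{FR07}, with the array transposed.

A {\it layer} is a word made of a left arm, a centre and a right arm. The arms are strings of columns, numbered outwards from the centre. Let $L(p,q)$ be the passage time over the centre together with $p$ columns on the left and $q$ on the right. This array is Monge, since optimal paths over nested intervals cross.

A {\it profile} is an integer sequence with steps $0$ or $1$. Let $F_\alpha$ be profiles such that $F_\alpha(p)$ is Monge in $(\alpha,p)$. The steps then decrease weakly in $\alpha$, so the family is determined by the $F_\alpha(0)$ and its {\it word}
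$$
c_p=\#\{\alpha:F_\alpha(p)-F_\alpha(p-1)=1\}.
$$
We write $F^c$ for the family with word $c$ and these initial values. The transposition $s_p$ of $c_p,c_{p+1}$ changes only the values at $p$, and
\begin{equation}\label{rel}
F^c(p)=\begin{cases}\min(F^c(p-1)+1,F^c(p+1)),&c_p\ge c_{p+1},\\ \max(F^c(p-1),F^c(p+1)-1),&c_p\le c_{p+1}.\end{cases}
\end{equation}
Two elementary facts will be used repeatedly. If $P$ and $P'$ are Monge, so is $\min_y(P_{\alpha y}+P'_{y\beta})$. If the increments of several sequences over a given step lie in an interval, so do those of their minimum and maximum.

The Demazure operators
$$
\pi_pf=\frac{w_{p+1}f-w_ps_pf}{w_{p+1}-w_p}
$$
are idempotent and obey the braid relations. Hence $\pi_\sigma$ is defined for a permutation $\sigma$ by any reduced word. For the longest permutation of an interval $J$ we write $\pi_J$. It projects onto the polynomials symmetric in $w_J$, and for $p,p+1\in J$
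\begin{equation}\label{adj}
\pi_J\pi_p=\pi_J,\qquad \pi_J(f\,\pi_pg)=\pi_J(g\,\pi_pf).
\end{equation}

Consider a right arm with parameters $w_1,w_2,\dots$. Let $\ell_x(p)$ be the passage time over its first $p$ columns using letters $\ge x$. Let $h_\alpha(p)=\max_x(g_\alpha(x)+\ell_x(p))$, where the integers $g_\alpha(x)$ do not depend on the arm. Denote by $G(c)$ the total weight of the arms with $h_\alpha\le F^c_\alpha$ for all $\alpha$.

\begin{prop}\label{exch}
If $c_p\ge c_{p+1}$ then
\begin{equation}\label{ex}
G(c)=\pi_pG(s_pc).
\end{equation}
Hence $\pi_JG(c)=G(c')$, where $c'$ is $c$ with the segment $J$ put in decreasing order. The same holds for a left arm.
\end{prop}

\begin{proof}
List the letters of columns $p$ and $p+1$ in increasing order, with column $p$ first in case of a tie. Treat letters of column $p$ as opening brackets and the others as closing brackets, and match them. The unmatched letters of column $p+1$ precede those of column $p$. Moving the division between them generates a {\it string} of configurations with the same matched pairs. With $m$ unmatched letters, their weights are $w_p^iw_{p+1}^{m-i}$ $(0\le i\le m)$ times a symmetric factor. Call the member $i=0$ extreme.

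For $q\ne p$, $h_\alpha(q)$ is constant on a string. Indeed the union of the two columns is constant, and if a subword takes $x\le y$ from the two columns then some matched pair lies in $[x,y]$. By (\ref{rel}) the condition at $p$ in $G(c)$ follows from those at $p\pm1$. Thus $G(c)$ is a sum over whole strings.

Take one of these strings. In its extreme member each letter of column $p$ can be followed by its partner. Therefore $h_\alpha(p)=\max(h_\alpha(p-1),h_\alpha(p+1)-1)$, and this member is counted in $G(s_pc)$. All other members have the same largest letter in column $p$, and so the same $h_\alpha(p)$. Hence $G(s_pc)$ counts either the whole string or its extreme member alone. In both cases $\pi_p$ gives the weight of the whole string. For a left arm, reverse the word and the alphabet.
\end{proof}

\section{A single layer}

The multiplicative form of (\ref{br}) is an average over $U(k)$. Put
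$$
R^\circ(X,Y)=\prod_{i,j}(1-x_i/y_j),\qquad [dZ]^\circ=\frac1{k!}\prod_{i\ne j}(1-z_i/z_j)\prod_i\frac{dz_i}{2\pi\ii z_i},
$$
and define $\langle f\rangle^\circ_{X,Y}$ as in (\ref{br}), on a circle with $X$ inside and $Y$ outside. For a symmetric Laurent polynomial $f$, the Cauchy determinant gives
\begin{equation}\label{cd}
\langle f\rangle^\circ_{X,Y}=\frac{R^\circ(X,Y)}{\Delta(X)\Delta(1/Y)}\sum_{\sigma\in S_k}{\rm sgn}\,\sigma\oint f(Z)\prod_i\frac{dz_i/(2\pi\ii z_i)}{(1-x_i/z_i)(1-z_i/y_{\sigma(i)})}.
\end{equation}
A power $z^m$ integrates to $x^m/(1-x/y)$ if $m\ge0$, and to $y^m/(1-x/y)$ if $m<0$. The poles cancel against $R^\circ$, so $\langle f\rangle^\circ$ is a Laurent polynomial, symmetric in $X$ and in $Y$. The following is a form of Day's formula \cite{Day}.

\begin{prop}\label{day}
For $W=(w_1,\dots,w_t)$ and $0\le e\le t$,
$$
\big\langle(\det Z)^{-e}\psi_W(Z)\big\rangle^\circ_{X,Y}=\pi_{[1,t]}\Big[\prod_{p\le t-e}\psi_{w_p}(X)\prod_{p>t-e}\phi_{w_p}(Y)\Big].
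$$
\end{prop}

\begin{proof}
First let $t=2$, $e=1$, and put $f(z)=(1+w_1z)(1+w_2z)/z$. Multiply both sides by $\det[1/(1-x_i/y_j)]$. They become
$$
\det\Big[\frac{f(x_i)}{1-x_i/y_j}-\frac1{x_i}\Big]\quad\text{and}\quad\pi_1\det\Big[\frac{f(x_i)}{1-x_i/y_j}-\frac1{x_i}-w_1\Big].
$$
A determinant is affine in a rank one perturbation, $f$ is symmetric in $w_1,w_2$, and $\pi_1w_1=0$. So the two agree.

Let $Q$ be the operator $(Qg)(Y)=\int g(X)[dX]^\circ/R^\circ(X,Y)$. By the Cauchy identity it retains the rational Schur functions $s_\lambda$ with $\lambda_1\le0$. The kernel of $QfQ$ is $\langle f\rangle^\circ/R^\circ$. By Pieri's rule $\Psi_p:=Q\psi_{w_p}Q=Q\psi_{w_p}$ and $\Phi_p:=Q\phi_{w_p}Q=\phi_{w_p}Q$. The case just proved reads $\Psi_{p+1}\Phi_p=\pi_p(\Phi_{p+1}\Psi_p)$. The general left side corresponds to $\Psi_t\cdots\Psi_{e+1}\Phi_e\cdots\Phi_1$, which is symmetric in $W$. Apply $\pi_{[1,t]}$, and use (\ref{adj}) to move each $\Phi$ to the left.
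\end{proof}

Mark positions $0=p_0<\dots<p_m$ and $0=q_0<\dots<q_n$ on the two arms, ending with their full lengths. Let $V_i$ and $V'_j$ be the parameters of the resulting blocks of columns. Let $l_{ij}\ge0$ be an integer Monge array with
$$
0\le l_{ij}-l_{i-1,j}\le p_i-p_{i-1},\qquad0\le l_{ij}-l_{i,j-1}\le q_j-q_{j-1},
$$
and define $d_{ij}$ from $l$ by (\ref{def}). The conditions $L(p_i,q_j)\le l_{ij}$ are equivalent to $L\le l$ for the extension
\begin{equation}\label{ext}
l(p,q)=\min_{i,j}\big(l_{ij}+(p-p_i)_++(q-q_j)_+\big),
\end{equation}
which is Monge with steps $0$ or $1$. Let $G_\lambda$ be the weight of the layers with $L\le l$, the centre running over the reading words of the semi-standard tableaux of shape $\lambda$. Let $J(v,u)$ result from operation (ii), with multiplicative averages, applied to
$$
\prod_{(i,j)\ne(0,0)}(\det Z_{ij})^{d_{ij}}\prod_i\psi_{V_i}(Z_{i0})\prod_j\psi_{V'_j}(Z_{0j}).
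$$

\begin{prop}\label{one}
With $v$ on a circle which has $b$ outside,
\begin{equation}\label{G1}
G_\lambda=(\det b)^{l_*}\int s_\lambda(v)(\det v)^{-l_{00}}\frac{J(v,b)}{R^\circ(v,b)}[dv]^\circ .
\end{equation}
Adjoining a common entry $z$ to $v$ and $u$ multiplies $J$ by $z^{l_{00}-l_*}\prod_w(1+wz)$, the product being over both arms.
\end{prop}

\begin{proof}
Let $c$ be the word of the profiles $l(\cdot,q_j)$, $0\le j\le n$. It is decreasing on each block, and block $i$ has $e_{ij}=l_{ij}-l_{i-1,j}$ entries greater than $j$. We sort $c$ and evaluate the averages in parallel.

Just before $Z_{ij}$ is averaged $(i\ge1)$, the part of the word beyond $p_{i-1}$ will consist of
\begin{itemize}
\item[(a)] the entries $<j$ in increasing order, an entry $a$ contributing a factor $\psi_w(Z_{i-1,a})$;
\item[(b)] the entries $\ge j$ of block $i$ in decreasing order, which together with $(\det Z_{ij})^{d_{ij}}$ contribute $(\det Z_{ij})^{-e_{ij}}\prod\psi_w(Z_{ij})$;
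\item[(c)] the remaining entries in increasing order, an entry $a$ contributing $\psi_w(Z_{ia})$, or $\phi_w(u)$ if $a=n+1$.
\end{itemize}
Here $w$ is the parameter at the current position of the entry. Let $S$ be the segment formed by (b) and the $j$'s of (c). By Proposition \ref{day} the average produces the operator $\pi_S$, sends the last $e_{ij}$ parameters of $S$ to $\phi_w(Z_{i,j+1})$, and sends the others to $\psi_w(Z_{i-1,j})$. The word is decreasing on $S$, so by Proposition \ref{exch} we may move its $j$'s to the front of $S$ at the cost of the same operator. Since $e_{ij}-d_{i,j+1}=e_{i,j+1}$, the description persists.

When only row $0$ remains, both sides of (\ref{G1}) carry the same product of operators, and the word is increasing. For this word the conditions reduce to $L(\rho_j,q_j)\le l_{0j}$, where $\rho_j$ counts the entries $\le j$. These concern nested subwords. A passage time is the length of the first row of the insertion tableau, and adding a column on either side obeys Pieri's rule \cite{Fu97}. The weight is therefore
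$$
\prod_{c_p=n+1}\psi_{w_p}(b)\cdot\big(Q_{l_{0n}}g_n\cdots Q_{l_{00}}g_0s_\lambda\big)(b),\qquad g_j=\psi_{V'_j}\prod_{c_p=j}\psi_{w_p},
$$
where $V'_0$ is empty and $Q_l=\det^lQ\det^{-l}$ retains $\lambda_1\le l$. The right side gives the same, because the kernels of row $0$ and the factor $1/R^\circ(v,b)$ multiply to $\prod_{j=0}^n1/R^\circ(Z_{0j},Z_{0,j+1})$.

Proposition \ref{day} applies along row $0$ too, with $e=l_{0j}-l_{00}$. For distinct parameters it makes $J$ a linear combination of the products $\psi_V(v)\psi_{V^c}(u)(\det u)^{l_{00}-l_*}$, where $V$ is a subset of the parameters and the coefficients do not depend on $k$. The last assertion follows.
\end{proof}

\section{Several layers}

Let $F_\alpha$ and $F'_\beta$ be Monge families of profiles on $\{0,\dots,N\}$, with words $c$ and $c'$. Put
\begin{equation}\label{aab}
a_{\alpha\beta}=\min_y\big(F_\alpha(y)+F'_\beta(y)+N-y\big).
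\end{equation}
Call families of profiles $h,h'$ {\it compatible} if $h\le F$ and $h'\le F'$ at $0$ and at $N$, and
$$
h_\alpha(y)+h'_\beta(N-y)\le a_{\alpha\beta}\quad\text{for all }\alpha,\beta,y.
$$
Let $\omega$ be the reversal of $w_1,\dots,w_N$, and write $\pi=\pi_\omega$.

\begin{prop}\label{gate}
There are integers $\mu(e,e')$, indexed by the rearrangements of $c$ and $c'$, with the following two properties. If $h'$ is Monge then
\begin{equation}\label{g1}
\one\{h,h'\text{ compatible}\}=\sum\mu(e,e')\,\one\{h\le F^e\}\,\one\{h'\le F'^{e'}\}.
\end{equation}
If $G$ and $G'$ satisfy (\ref{ex}) then
\begin{equation}\label{g2}
\sum\mu(e,e')\,G(e)\cdot\omega G'(e')=\pi\big[G(c)G'(c')\big].
\end{equation}
\end{prop}

\begin{proof}
For Monge $h'$ obeying the conditions at $0$ and $N$, put
$$
h'^*_\alpha(y)=\min\Big(F_\alpha(0)+y,\ \min_\beta\big(a_{\alpha\beta}-h'_\beta(N-y)\big),\ F_\alpha(N)\Big).
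$$
These are profiles. They have the same end values as $F$, since $a_{\alpha\beta}$ is at least $F_\alpha(0)+F'_\beta(N)$ and at least $F_\alpha(N)+F'_\beta(0)$. The array $a$, bordered by a first column $F_\alpha(0)$ and a last column $F_\alpha(N)$, is Monge. So is $-h'_\beta(N-y)$, bordered by $y$ and $0$. Hence $h'^*$ is Monge, and equals $F^e$ for a rearrangement $e$ of $c$. Compatibility means $h\le h'^*$.

With the roles exchanged, each $F^e$ has a dual $F'^{e^*}$. The inequality $h'\le F'^{e^*}$ holds exactly when $h'$ obeys the end conditions and $h'^*\ge F^e$. Order the words $e$ by the pointwise order of $F^e$. M\"obius inversion writes $\one\{h'^*=F^e\}$ in terms of the $\one\{h'\le F'^{e_1^*}\}$ with $e_1\ge e$. Multiplying by $\one\{h\le F^e\}$ and summing defines $\mu$ and gives (\ref{g1}). The left side of (\ref{g2}) is then $\sum_eG(e)E(e)$, where
$$
\sum_{e_1\ge e}E(e_1)=\omega G'(e^*).
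$$

Let $e^+$ and $e^-$ be the decreasing and increasing rearrangements of $c$. Put $f=G(e^-)$, $g=\omega G'(e^{+*})$ and $\pi'_p=\omega\pi_{N-p}\omega$. Duality turns the second case of (\ref{rel}) at $p$ into the first case at $N-p$. So (\ref{ex}) gives, for all $\sigma\in S_N$,
$$
G(\sigma e^+)=\pi_{\sigma\omega}f,\qquad \omega G'((\sigma e^+)^*)=\pi'_\sigma g.
$$
The operators $\bar\pi'_p=\pi'_p-1$ obey the braid relations, and $\pi'_\sigma=\sum_{\tau\le\sigma}\bar\pi'_\tau$ in Bruhat order \cite{LS90}. Also $\bar\pi'_\tau g=0$ unless $\tau$ is the shortest permutation taking $e^+$ to $\tau e^+$. For such permutations, $\tau\le\sigma$ is equivalent to $\tau e^+\ge\sigma e^+$ by the tableau criterion \cite[Ch.~2]{BB05}. Thus $E(\sigma e^+)=\bar\pi'_\sigma g$ for the shortest $\sigma$, and our sum is the left side of
\begin{equation}\label{pd}
\sum_{\sigma\in S_N}\pi_{\sigma\omega}f\cdot\bar\pi'_\sigma g=\pi(f\cdot\omega g).
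\end{equation}

The identity (\ref{pd}) holds for arbitrary $f,g$. To see this, pair $\sigma$ with $s_p\sigma$ and use
$\pi_pf_1\cdot g_1+f_1\cdot\bar\pi'_pg_1=\pi_p(f_1\cdot s_pg_1)$,
which shows that the left side is symmetric. Each side is a combination of the expressions $\tau f\cdot\tau'g$ with rational coefficients, and by symmetry is determined by its terms with $\tau=\omega$. On the left these come only from $\sigma={\rm id}$, and they agree with those on the right.

It remains to show that $\pi[G(e^-)G'(e^{+*})]=\pi[G(c)G'(c')]$. If $c_p>c_{p+1}$, exchange these entries and put $c'_p,c'_{p+1}$ in decreasing order. By (\ref{adj}) and (\ref{ex}) the right side is unchanged. So is $a$, because both before and after the move (\ref{rel}) makes the term $y=p$ of (\ref{aab}) redundant. We may therefore assume that $c=e^-$, say $F_\alpha(y)=F_\alpha(0)+(y-\rho_\alpha)_+$. Then $a_{\alpha\beta}=F_\alpha(0)+F'_\beta(\rho_\alpha)+N-\rho_\alpha$, and the dual of $F^{e^+}$ is
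$$
y\mapsto\min_\rho\big(F'_\beta(\rho)+(y-\rho)_+\big),
$$
where $\rho$ ranges over $0$, $N$ and the $\rho_\alpha$. Thus $e^{+*}$ is $c'$ put in decreasing order on each constant segment of $e^-$. As $G(e^-)$ is symmetric on these segments, (\ref{adj}) completes the proof.
\end{proof}

Now take $T$ layers, the $r$th with $k_r$ letters, weights $b^r$, a centre of shape $\lambda^r$, and an array $l^r$ as in Section 4. Cut each arm into $s$ gates, numbered from left to right, gate $g$ having $N_g$ columns. Positions in a gate are counted from the end nearer the centre. The marked positions in a gate of length $N$ are $0=y_0<\dots<y_{n+1}=N$. They are the same for the right arm of layer $r$ and the left arm of layer $r+1$, and $n=n_r$.

Stack these two arms, the letters of layer $r+1$ being the larger. Column $y$ of a gate in layer $r$ and column $N+1-y$ in layer $r+1$ then form a single column, with parameter $w_y$. Define $L(\gamma)$ as in (\ref{route}): a route leaves one layer at position $y$ of its gate and enters the next at position $N-y$. Define $l(\gamma)$ by minimizing the sum of the entries of the $l^r$, now with the {\it same} position $y$ in both layers and a toll $N-y$. By (\ref{ext}) the minimum is attained at marked positions. Let $\cG_\lambda(b)$ be the weight of the event that $L(\gamma)\le l(\gamma)$ for all $\gamma$.

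Let $H^\circ(v,u)$ result from operations (i) and (ii), with multiplicative averages, applied to
\begin{equation}\label{dint}
\prod_r\prod_{(i,j)\ne(0,0)}(\det Z^r_{ij})^{d^r_{ij}}\prod_{\rm gates}\Big(\psi_W(M_n)\prod_{j=1}^n\Big(\frac{\det U_j}{\det M_j}\Big)^{y_{j+1}-y_j}\Big),
\end{equation}
where $W$ lists the parameters of the gate.

\begin{prop}\label{many}
We have
\begin{equation}\label{GT}
\cG_\lambda(b)=\int H^\circ(v,b)\prod_{r=1}^T\frac{(\det b^r)^{l^r_*}\,s_{\lambda^r}(v^r)\,[dv^r]^\circ}{(\det v^r)^{l^r_{00}}\,R^\circ(v^r,b^r)} .
\end{equation}
Adjoining a common entry to $v^r$ and $u^r$ multiplies $H^\circ$ by the factor in Proposition \ref{one}.
\end{prop}

\begin{proof}
We claim that $\cG_\lambda$ is obtained from $\prod_rG_{\lambda^r}$ by applying $\pi$ in every interior gate. In this product column $y$ of a gate has parameter $w_y$ in both layers.

Use induction on the number of layers, allowing routes to end at any position $q$ of the last right arm. The parts of routes preceding layer $r$ form an ordered list $\cP_r$, where
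\begin{equation}\label{past}
\cP_1=(x_s,\dots,x_0),\qquad \cP_{r+1}=(x_s,\ \cP_rI_s,\ x_{s-1},\ \dots,\ \cP_rI_1,\ x_0).
\end{equation}
The levels $F_\alpha(q)$, $\alpha\in\cP_r$, form a Monge family of profiles. This follows inductively from the two facts stated after (\ref{rel}). The first applies within a gate, and the second compares a gate with its ends. The corresponding passage times $h_\alpha(q)$ have the form required by Proposition \ref{exch}.

To add layer $r+1$, index $h'$ and $F'$ by the position on its right arm. The conditions involving this layer or the time $t_r$ say exactly that $h$ and $h'$ are compatible in every gate. Multiply the identities (\ref{g1}) over the gates and sum over configurations. Each term factors into a weight for the first $r$ layers and a weight for the new layer, the latter with parameters reversed in each gate. Both satisfy (\ref{ex}), so (\ref{g2}), applied gate by gate, proves the claim.

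Now insert (\ref{G1}). The parameters of a gate occur only through $\pi[\prod_j\psi_{W_j}(U_j)]$, where $W_j$ is its $j$th block. Proposition \ref{day}, with $K$ in place of $k$, gives
$$
\pi_{[1,y_{j+1}]}\big[\psi_{W_0\cup\dots\cup W_{j-1}}(M_{j-1})\psi_{W_j}(U_j)\big]
=\Big\langle\psi_{W_0\cup\dots\cup W_j}(M_j)\Big(\frac{\det U_j}{\det M_j}\Big)^{|W_j|}\Big\rangle^\circ_{M_{j-1},U_j}.
$$
Using this for $j=1,\dots,n$ yields (\ref{GT}). The factor in Proposition \ref{one} is symmetric in the parameters, and so commutes with each $\pi$.
\end{proof}

Our estimates rest on reading (\ref{GT}) backwards. Adding an integer $t$ to $l^r$ and to all parts of $\lambda^r$ multiplies $\cG_\lambda(u)$ by $(\det u^r)^t$, and we use this to define $\cG_\lambda$ for signatures. Orthogonality of characters gives, for $|v^r_i|<|u^r_j|$,
\begin{equation}\label{pos}
H^\circ(v,u)=\prod_r\frac{(\det v^r)^{l^r_{00}}R^\circ(v^r,u^r)}{(\det u^r)^{l^r_*}}\ \sum_\lambda\cG_\lambda(u)\prod_rs_{\lambda^r}(1/v^r).
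\end{equation}

In each gate expand $\psi_W(M_n)=\sum_\nu s_{\nu'}(W)s_\nu(M_n)$, and let $H^\circ_\nu$ be the coefficient of $\prod_{\rm gates}s_{\nu'}(W)$ in $H^\circ$. A route uses the stacked word of a gate only through a passage time restricted to an interval of letters. This depends only on the insertion tableau. By the dual RSK correspondence, the same coefficient of $\cG_\lambda$ thus enumerates some of the tableaux of shapes $\lambda$ and $\nu$. It vanishes unless $\lambda^r_1\le l^r_{00}$ for all $r$. Hence (\ref{pos}) and the Cauchy identity give
\begin{equation}\label{pb}
|H^\circ_\nu(v,u)|\le\prod_r\frac{|R^\circ(v^r,u^r)|}{R^\circ(|v^r|,|u^r|)}(\det|u^r|)^{l^r_{00}-l^r_*}\prod_{\rm gates}s_\nu(|u^r|,|u^{r+1}|),
\end{equation}
where in the last product $t_r$ is the time of the gate.

\section{The Brownian limit}

Take generic admissible data and let $\epsilon\to0$. Put all $w=1$, and
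$$
N_g=2\lfloor4|I_g|\epsilon^{-2}\rfloor,\qquad y_j=\tfrac12N_g-\sum_{i\ge j}\lfloor\delta_i/\epsilon\rfloor\quad(1\le j\le n).
$$
Let $l^r_{ij}$ be the sum of $\lfloor A^r_{ij}/\epsilon\rfloor$, a large constant, and half the length of the complete gates up to the marked positions $i$ and $j$. For small $\epsilon$, admissibility gives the hypotheses of Section 4.

Replace every variable $z$ by $e^{\epsilon z}$, and let $H^\epsilon_{\mathbf k}$ be $H^\circ$ divided by $2^{NK}$ for each gate. In (\ref{dint}) the powers $N/2$ of $\det U_n$ cancel, leaving the factor
$$
2^{-NK}\psi_W(M_n)(\det M_n)^{-N/2}=\E\Big[\frac{s_\nu(M_n)}{s_\nu(1^K)}(\det M_n)^{-N/2}\Big].
$$
Here the numbers $m_i=\nu_i+K-i$ have the Krawtchouk law, proportional to $\Delta(m)^2\prod\binom{N+K-1}{m_i}$ \cite{Jo01}. By Stirling's formula $\kappa^\epsilon=\epsilon(\nu-N/2)$ converges in law to the ordered $\kappa$, with bounded exponential moments of all orders. We write accordingly $H^\epsilon_{\mathbf k}=\E H^\epsilon_{\mathbf k,\kappa^\epsilon}$.

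Below $k=\sum k_r\ge1$, $z=(v,u)$, and $\|\cdot\|$ is the Euclidean norm. Constants $C,c>0$ do not depend on $\mathbf k$ and are uniform for bounded data.

\begin{prop}\label{H}
The function $H_{\mathbf k}$ is entire, and $H^\epsilon_{\mathbf k}\to H_{\mathbf k}$ locally uniformly. It extends continuously to all admissible data. Adjoining a common entry $\zeta$ to $v^r$ and $u^r$ multiplies it by $e^{\theta^r_+(\zeta)-\theta^r_-(\zeta)}$. Moreover
\begin{equation}\label{Hb}
\log|H_{\mathbf k}(z)|\le Ck^{2-1/50}+Ck^{1/5}\|z\|^2 .
\end{equation}
\end{prop}

\begin{proof}
{\it Convergence.} Almost surely the $\kappa$'s, $d$'s and $\delta$'s together are linearly independent over $\mathbb Q$. Let $\kappa^\epsilon$ tend to such a $\kappa$. For this step write the multiplicative variables as $1+\epsilon\zeta_i$. The integrands are then finite sums of terms
$$
P_\epsilon(\zeta)\prod_i(1+\epsilon\zeta_i)^{m_i}\Big/\prod(\zeta_i-\zeta_j),
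$$
with a fixed product of differences in the denominator. The polynomial $P_\epsilon$ has bounded degree and converges, and $\epsilon m_i\to\sigma_i$. A residue at $\zeta_i=\zeta_j$ preserves this form and commutes with the limit.

Each averaged tuple has its own parameter, $\delta_j$ for $M_j$ and $d_{ij}$ for $Z_{ij}$, which is absent from the exponents of the tuples averaged earlier. When one of its variables is integrated, $\sigma_i$ contains a non-zero multiple of this parameter, so $\sigma_i\ne0$. For small $\epsilon$ there is therefore no pole at the origin if $\sigma_i>0$, and none at infinity if $\sigma_i<0$. The integral is given by the residues inside or outside the circle respectively. In the limit this is the rule following (\ref{br}).

Thus at every stage we have convergence away from finitely many hyperplanes. By the maximum principle we have locally uniform convergence everywhere, to an entire function. In particular $H^\epsilon_{\mathbf k,\kappa^\epsilon}$ converges to the result of operations (i) and (ii).

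{\it A first bound.} Recall that Newton polytopes add under multiplication. So by (\ref{cd}), one average increases the largest norm of an exponent vector by at most a factor $2$ and an amount depending only on $k$. For small $\epsilon$, $H^\epsilon_{\mathbf k,\kappa}$ is thus a finite combination of exponentials $e^{\xi\cdot z}$ with $\xi$ real and
$\|\xi\|\le\varrho:=C(\|\kappa\|+\sqrt k)$.

On the set where all ${\rm Re}\,u=0$ and all ${\rm Re}\,v=-1$, (\ref{pb}) bounds this function by $\prod_{r,i,j}2|u^r_j-v^r_i|$. Write $z=z^0+y$ with $z^0$ in this set and $y$ real. Then
$$
\zeta\mapsto H^\epsilon_{\mathbf k,\kappa}(z^0+\zeta y)\,e^{-\varrho\|y\|\zeta}(1+\zeta)^{-k^2}
$$
is bounded in the right half plane, and is at most $(C+C\|z\|)^{k^2}$ on its boundary. Taking $\zeta=1$ gives
$$
|H^\epsilon_{\mathbf k,\kappa}(z)|\le(C+C\|z\|)^{k^2}e^{\varrho(\|z\|+\sqrt k)} .
$$
This permits us to take expectations, proving $H^\epsilon_{\mathbf k}\to H_{\mathbf k}$. The rule for a common entry now follows from Proposition \ref{many}. Since $\E e^{c\|\kappa\|^2}\le e^{Ck^2}$ for the GUE, we also obtain
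\begin{equation}\label{b1}
\log|H_{\mathbf k}(z)|\le Ck^2\log2k+C\|z\|^2 .
\end{equation}

{\it The improved bound.} When ${\rm Re}\,v^r_i<{\rm Re}\,u^r_j$ for all $r,i,j$, the averaged form of (\ref{pb}) gives in the limit
\begin{equation}\label{b2}
|H_{\mathbf k}(z)|\le e^{C(k+\|z\|^2)}\prod_{r,i,j}\frac{|u^r_j-v^r_i|}{{\rm Re}(u^r_j-v^r_i)} .
\end{equation}
For arbitrary $z$, let $g(\zeta)$ be $H_{\mathbf k}$ with each entry $v_i$ replaced by $v_i-\zeta(1+|v_i|)$, and each $u_j$ by $u_j+\zeta(1+|u_j|)$. Put $\Lambda=2k^{1/20}$ and $B=C\Lambda^4(k+\|z\|^2)$. On the disc $|\zeta-\Lambda|\le\Lambda^2$, (\ref{b1}) gives $\log|g|\le B+Ck^2\log2k$. On the radius $[\Lambda,\Lambda+\Lambda^2]$, (\ref{b2}) gives $\log|g|\le B+Ck^2\Lambda^{-2}$. In the disc slit along this radius, the circle has harmonic measure $\frac4\pi\arctan\Lambda^{-1/2}$ as seen from $0$. Subharmonicity of $\log|g|$ yields (\ref{Hb}).

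{\it Continuity.} If two sets of data differ by at most $\eta$, the levels $l(\gamma)$ for one lie between those obtained from the other on adding $\pm t$ to every $l^r$, where $t=\lceil C\eta/\epsilon+C\rceil$. The coefficients of $\cG_\lambda$ increase with the levels. So the sums in (\ref{pos}) differ by at most $\varpi^t-\varpi^{-t}$ times the sum at $(|v|,|u|)$, where $\varpi=\prod_r|\det u^r/\det v^r|$. Hence $H_{\mathbf k}(z)$ is locally Lipschitz in the data for $z$ in the region of (\ref{b2}). Vitali's theorem and (\ref{b1}) give the continuous extension for all $z$.
\end{proof}

Consider next $T$ independent layers of Brownian last passage percolation. Layer $r$ has $k_r$ motions with variance $2$ and drifts $2\beta^r_i$. Let $S_r(x,y)$ be its passage time from $x$ to $\tau_r+y$, where $\tau_r>D$, and define $S(\gamma)$ from the $S_r$ as in (\ref{route}). Put
$$
\Xi_{\mathbf k}(v,u)=H_{\mathbf k}(v,u)\prod_{r,i}\frac{\exp\big((\tau_r-D)(v^r_i)^2-A^r_{00}v^r_i\big)}{\exp\big((\tau_r+D)(u^r_i)^2-A^r_*u^r_i\big)} .
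$$
By Proposition \ref{H}, deleting a common entry of $v^r$ and $u^r$ leaves $\Xi$ unchanged. For generic data,
\begin{equation}\label{BL}
\Pr\big(S(\gamma)\le a(\gamma)\text{ for all }\gamma\big)=\int\Xi_{\mathbf k}(v,\beta)\prod_r\frac{[dv^r]}{R(v^r,\beta^r)},
\end{equation}
along vertical lines to the left of the $\beta$'s.

To see this, let the centre of layer $r$ consist of $2\lfloor4(\tau_r-D)\epsilon^{-2}\rfloor$ columns with $w=1$, and take half this number as the constant in $l^r$. By dual RSK, $s_{\lambda^r}(v^r)$ in (\ref{GT}) is then replaced by the product of the $\psi_w(v^r)$ over these columns. Put $b=e^{\epsilon\beta}$ and divide by the total weight. By Donsker's theorem the centred $\epsilon L(\gamma)$ converge jointly to the $S(\gamma)$. The centred $\epsilon l(\gamma)$ converge to (\ref{lev}), as the positions $0$ and $N$ of a gate are too costly by $N/2$.

On the right, (\ref{pb}) bounds $H^\epsilon/\prod_r(\epsilon^{-k_r^2}R^\circ)$ uniformly on the contours, and the central columns supply a Gaussian bound. Dominated convergence gives (\ref{BL}) when no $a(\gamma)$ is an atom of $S(\gamma)$. This restriction is removed by adding a common constant to all the $A^r$, since the left side is monotone in that constant and the right side continuous.

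\section{The limit of many lines}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that the data are generic. Give each layer $N$ Brownian motions, and put
$$
q_r=\big(N/(t_r-t_{r-1})\big)^{1/3},\qquad\beta^r_i=-q_r,\qquad\tau_r=N/(2q_r^2).
$$
After Brownian scaling, \cite[Theorem 1.3]{DOV} states that $S_r-N/q_r$ converges in law to $\cL(\cdot,t_{r-1};\cdot,t_r)$, uniformly on compact sets. The landscape is independent over disjoint time intervals, and the gates are compact. So on adding $N/q_r$ to $A^r$, the left side of (\ref{BL}) tends to that of (\ref{F}), provided no level is an atom.

Make the $\beta^r_i$ distinct for the moment, and move the contours in (\ref{BL}) to $\Gamma$. For large $N$ this is allowed by (\ref{b1}), as $\tau_r\to\infty$. A residue at $v_i=\beta_j$ deletes this pair from $\Xi$. Let $P(z)=\prod_j(z-\beta_j)$. If $k$ variables of a layer remain, together with a $k$-subset $V$ of the $\beta$'s, the contribution is
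$$
\int_{\Gamma^k}\frac{\Xi(v,V)\prod_iP(v_i)\,[dv]}{R(v,V)R(V,v)\prod_{\beta\in V,\,\beta'\notin V}(\beta-\beta')} .
$$
Writing the sum over $V$ as an integral around the $\beta$'s turns (\ref{BL}) into
\begin{equation}\label{ser}
\sum_{k_1,\dots,k_T\le N}\int\Xi_{\mathbf k}(v,u)\prod_r\frac{[dv^r][du^r]}{R(v^r,u^r)R(u^r,v^r)}\prod_i\frac{P_r(v^r_i)}{P_r(u^r_i)} .
\end{equation}
We may now put $\beta^r_i=-q_r$. By the Cauchy determinant, (\ref{ser}) has the form (\ref{F}) with $\frac13(t_r-t_{r-1})z^3$ replaced by $N\varphi(z/q_r)$, where $\varphi(z)=\log(1+z)-z+z^2/2$. The integrands therefore converge pointwise.

For $u^r$ use the part of $-\Gamma$ inside the circle $|u+q_r|=q_r$, closed along this circle. From $\varphi'(z)=z^2/(1+z)$ we find
$$
\frac d{dt}{\rm Re}\,\varphi(te^{\pm\ii\pi/3})\le-\frac{t^2}{2(1+t)}\quad(t\ge0),\qquad
\frac d{dt}{\rm Re}\,\varphi(te^{\pm2\ii\pi/3})\ge\frac{t^2}2\quad(0\le t\le1).
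$$
On the closing arc ${\rm Re}\,\varphi(e^{\ii t}-1)=(1-\cos t)^2\ge\frac14$. So the exponential factor of each variable $\zeta$ is at most $C\exp(-c|\zeta|^2\min(|\zeta|,N^{1/3}))$. As $k\le TN$, half of this exponent absorbs the term $Ck^{1/5}|\zeta|^2$ of (\ref{Hb}) for large $N$, at a cost $e^{Ck^{3/5}}$. Apart from the determinants, the integrand is thus at most
\begin{equation}\label{dom}
\exp\big(Ck^{2-1/50}-c\|z\|^2\big).
\end{equation}

Since $1/(v-u)=\int_0^\infty e^{-vt}e^{ut}dt$, the Cauchy--Schwarz inequality bounds $|\det[1/(v_i-u_j)]|^2$ by
$$
\det\Big[\frac1{v_i+\bar v_j}\Big]=\prod_i\frac1{2{\rm Re}\,v_i}\prod_{i<j}\Big|\frac{v_i-v_j}{v_i+\bar v_j}\Big|^2
$$
times the same expression in $-u$. All factors are at most $1$. A pair whose moduli are within a ratio $2$ contributes at most $7/9$. Some layer has $k_r\ge k/T$. If all its $|v_i|\le k^2$, they lie in $O(\log k)$ dyadic annuli, and for large $k$ there are at least $ck^2/\log k$ such pairs. Otherwise (\ref{dom}) supplies a factor $e^{-ck^4/2}$.

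For large $k$ the term $\mathbf k$ is therefore at most $\exp(Ck^{2-1/50}-ck^2/\log k)$, uniformly in $N$. Dominated convergence gives (\ref{F}), and shows that its right side is continuous in the data. Now approximate arbitrary admissible data by generic ones whose levels avoid the atoms, once from above and once from below. This gives (\ref{F}) in general.
\end{proof}

\section{Recovery of the joint law}

The parts of routes following layer $r$ form an ordered list $\cF_r$, where
$$
\cF_T=(x_0,\dots,x_s),\qquad\cF_r=(x_0,\ I_1\cF_{r+1},\ x_1,\ \dots,\ I_s\cF_{r+1},\ x_s).
$$
With $\cP_r$ as in (\ref{past}), let $\cC$ be the cone of real functions $a$ on routes such that
\begin{itemize}
\item[(C1)] $a(\alpha\beta)$ is Monge on $\cP_r\times\cF_r$ for each $r$;
\item[(C2)] $a(\alpha x^\pm)+a(x^\pm\beta)\le a(\alpha I\beta)$ for each route $\alpha I\beta$ through a gate $I=[x^-,x^+]$.
\end{itemize}

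\begin{prop}\label{cone}
The vector $(\cL(\gamma))$ lies in $\cC$. This cone has non-empty interior, and each of its points is given by (\ref{lev}) for admissible data.
\end{prop}

\begin{proof}
Condition (C2) is clear. For (C1), let $\alpha$ precede $\alpha'$ and $\beta$ precede $\beta'$. Take optimal sequences $z$ for $\alpha'\beta'$ and $z'$ for $\alpha\beta$. Let $t_p$ be the last time at which $\alpha,\alpha'$ differ, and $t_q$ the first at which $\beta,\beta'$ differ. Then $z_p\le z'_p$ and $z_q\ge z'_q$. Exchange the tails from the first $i>p$ with $z_i\ge z'_i$. The new sequences belong to $\alpha'\beta$ and $\alpha\beta'$. Their total is no smaller, by the crossing inequality in layer $i$.

For an interior point, replace $\cL$ in each layer by $\eta xy+V(x)+V(y)$, where $V(x)=(x-x^-)(x^+-x)$ on each gate. For small $\eta>0$ the optimal sequences are interior to their gates, so (C2) is strict. The exchange of tails gains $\eta(z'_{i-1}-z_{i-1})(z_i-z'_i)$, which is positive unless $z_i=z'_i$. In that case the new sequences are not stationary in their $i$th coordinate, and can be improved. So (C1) is strict too.

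Given $a\in\cC$, use $\cF_{r+1}$ as the labels of each gate at the interior time $t_r$. The columns of $A^r$ are then indexed by $\cF_r$. Give label $\xi$ of the gate $I=[x^-,x^+]$ the toll $o_\xi=a(x^-\xi)-a(x^+\xi)$, which decreases weakly in $\xi$ by (C1). Put $\chi(I\xi)=a(x^-\xi)$, and $\chi(x)=0$ for a point. For a row which is a point $x$, or a label $\xi$ of $I$, define
\begin{equation}\label{AA}
A^r(x,\beta)=a(x\beta)-\chi(\beta),\qquad A^r(\xi,\beta)=\max\big(A^r(x^+,\beta),\ A^r(x^-,\beta)-o_\xi\big).
\end{equation}

Then $A^r(\xi,\beta)=A^r(x^+,\beta)+(o_\beta-o_\xi)_+$ and $A^r(x^-,\beta)=A^r(x^+,\beta)+o_\beta$. Together with (C1) for $r=1$, this gives the Monge property, and (\ref{adm}) down the columns. Along a row $x$, (\ref{adm}) is (C2) for the first and last steps of a gate and (C1) for the others. It passes to the rows $\xi$ by taking a maximum. Finally (C1) gives
$$
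\min_\xi\Big(a(\alpha I\xi)+\max_\pm\big(a(x^\pm\beta)-a(x^\pm\xi)\big)\Big)=a(\alpha I\beta),
$$
the minimum being attained at $\xi=\beta$. Using this at the successive gates of $\gamma$ shows that (\ref{lev}) returns $a(\gamma)$.
\end{proof}

Thus (\ref{F}) and (\ref{AA}) give the distribution function $F$ of $S=(\cL(\gamma))$ on all of $\cC$. The law of $S$ can charge the boundary of $\cC$, so we cannot simply differentiate.

Write the inequalities (C1), (C2) as $\ell_e(a)\ge0$. Fix positive numbers $\eta_e$, linearly independent over $\mathbb Q$, and put $\cC_t=\{a:\ell_e(a)\ge t\eta_e\text{ for all }e\}$. Fix a linear form $\ell$ with positive coefficients which lies in no proper subspace spanned by coordinates and forms $\ell_e$. Call $(J,E)$ a {\it basis} if the coordinates in $J$ and the $\ell_e$, $e\in E$, form a basis of the linear forms in which $\ell$ has positive coefficients.

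For a basis, let $b(y)$ be the vector with $b_J=y$ and $\ell_e(b)=t\eta_e$ for $e\in E$. Write $d_JF(b(y))$ for the measure $\Pr(S_J\in dy,\ S\le b(y))$. It is the limit of mixed differences of $F$ in the coordinates $J$ near $b(y)$. When $b(y)\in\cC_t$ it involves only values given by Theorem \ref{main}.

\begin{thm}\label{inv}
For bounded continuous $f$, with $t$ avoiding a countable set,
\begin{equation}\label{law}
\E f(S)=\lim_{t\downarrow0}\sum_{{\rm bases}\ (J,E)}\ \int_{b(y)\in\cC_t}f(b(y))\,d_JF(b(y)).
\end{equation}
Further, let $(\mathbf p_i;\mathbf q_i)$ be any finite family of time-ordered pairs of space-time points. Let the $t_r$ and $x_1,\dots,x_{s-1}$ list their coordinates, and put $x_s=-x_0=X$. Then with probability $1-O(e^{-cX^3})$, each $\cL(\mathbf p_i;\mathbf q_i)$ is the maximum of $\cL(\gamma)$ over the routes from $\mathbf p_i$ to $\mathbf q_i$. In particular the limit $X\to\infty$ of (\ref{law}) gives every finite-dimensional distribution of the directed landscape.
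\end{thm}

\begin{proof}
Minimize $\ell(b)$ subject to $b\in\cC_t$ and $b\ge S$. Adding a multiple of the duration of a route preserves the $\ell_e$, so $\cC$ has an interior point $a^0\ge0$. Since $S+Cta^0$ is feasible, the minimizer $b^t$ exists and $b^t=S+O(t)$. It is unique by the choice of $\ell$.

A linear dependence among the constraints which are tight at $b^t$ would force one of finitely many linear forms in $S$ to equal a fixed non-zero multiple of $t$. For all but countably many $t$ this has probability zero. By linear programming duality the tight constraints then form a basis. It is the only basis for which $b(S_J)$ is feasible, since any such vector is optimal. The sum in (\ref{law}) is therefore $\E f(b^t)$, which tends to $\E f(S)$.

The restricted maximum equals $\cL(\mathbf p_i;\mathbf q_i)$ whenever the geodesic stays in $[-X,X]$. By \cite[Theorem 1.7]{DOV}, the cube of the largest deviation of a geodesic from the straight line has a finite exponential moment. This gives the stated probability.
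\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDJ99} J.~Baik, P.~Deift and K.~Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, J.~Amer.~Math.~Soc. 12 (1999).
\bibitem{BR01} J.~Baik and E.M.~Rains, Algebraic aspects of increasing subsequences, Duke Math.~J. 109 (2001).
\bibitem{BB05} A.~Bj\"orner and F.~Brenti, {\it Combinatorics of Coxeter groups}, Springer, 2005.
\bibitem{BGW} A.~Borodin, V.~Gorin and M.~Wheeler, Shift-invariance for vertex models and polymers, Proc.~London Math.~Soc. 124 (2022).
\bibitem{Da22} D.~Dauvergne, Hidden invariance of last passage percolation and directed polymers, Ann.~Probab. 50 (2022).
\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, The directed landscape, Acta Math. 229 (2022).
\bibitem{DS26} D.~Dauvergne and F.~Syed, Down-the-middle isometries for the Airy and KPZ sheets, arXiv:2609.26902.
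\bibitem{DZ24} D.~Dauvergne and L.~Zhang, Characterization of the directed landscape from the KPZ fixed point, arXiv:2412.13032.
\bibitem{Day} K.M.~Day, Toeplitz matrices generated by the Laurent series expansion of an arbitrary rational function, Trans.~Amer.~Math.~Soc. 206 (1975).
\bibitem{FR07} P.J.~Forrester and E.M.~Rains, Symmetrized models of last passage percolation and non-intersecting lattice paths, J.~Stat.~Phys. 129 (2007).
\bibitem{Fu97} W.~Fulton, {\it Young tableaux}, Cambridge University Press, 1997.
\bibitem{Ge90} I.M.~Gessel, Symmetric functions and P-recursiveness, J.~Combin.~Theory A 53 (1990).
\bibitem{Jo01} K.~Johansson, Discrete orthogonal polynomial ensembles and the Plancherel measure, Ann.~Math. 153 (2001).
\bibitem{JR21} K.~Johansson and M.~Rahman, Multitime distribution in discrete polynuclear growth, Comm.~Pure Appl.~Math. 74 (2021).
\bibitem{Ka93} M.~Kashiwara, The crystal base and Littelmann's refined Demazure character formula, Duke Math.~J. 71 (1993).
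\bibitem{KM05} A.~Knutson and E.~Miller, Gr\"obner geometry of Schubert polynomials, Ann.~Math. 161 (2005).
\bibitem{LS90} A.~Lascoux and M.-P.~Sch\"utzenberger, Keys and standard bases, in {\it Invariant theory and tableaux}, Springer, 1990.
\bibitem{LL25} Y.~Liao and Z.~Liu, Multipoint distributions of the KPZ fixed point with compactly supported initial conditions, arXiv:2509.03246.
\bibitem{Li22} Z.~Liu, Multipoint distribution of TASEP, Ann.~Probab. 50 (2022).
\bibitem{Li22b} Z.~Liu, One-point distribution of the geodesic in directed last passage percolation, Probab.~Theory Related Fields 184 (2022).
\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik, The KPZ fixed point, Acta Math. 227 (2021).
\bibitem{PS02} M.~Pr\"ahofer and H.~Spohn, Scale invariance of the PNG droplet and the Airy process, J.~Stat.~Phys. 108 (2002).
\bibitem{Ra98} E.M.~Rains, Increasing subsequences and the classical groups, Electron.~J.~Combin. 5 (1998).
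\bibitem{Ti15} A.~Tiskin, Fast distance multiplication of unit-Monge matrices, Algorithmica 71 (2015).
\end{thebibliography}

\end{document}
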